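\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\id}{\mathrm{id}}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Minimal Homeomorphisms on Contractible Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a minimal, uniquely ergodic homeomorphism of an infinite, contractible, compact metric space. Consequently, every finite connected CW complex is homotopy equivalent to a compact metric space with a minimal homeomorphism. We also show that the $p$-adic integers act freely on a contractible compact metric space.
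\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\thethm}{\Alph{thm}}

Algebraic topology restricts the spaces that can carry a minimal homeomorphism. By the Lefschetz fixed point theorem, every self-map of a contractible compact absolute neighbourhood retract (ANR) has a fixed point. By a theorem of Fuller (\cite{Fu53}), every homeomorphism of a finite complex with non-zero Euler characteristic has a periodic point. Both results require the space to be locally well behaved. Without that assumption, it has to our knowledge remained open whether a contractible compact metric space with more than one point can admit a minimal homeomorphism.

On the side of homotopy, Kinoshita found a contractible continuum with a fixed-point-free self-map (\cite{Ki53}). His example does not address minimality.

On the side of cohomology, Deeley, Putnam and Strung constructed minimal homeomorphisms on infinite compact metric spaces with the \v{C}ech cohomology and $K$-theory of a point (\cite{DPS18}). They later realised the cohomology and $K$-theory of every finite connected CW complex (\cite{DPS23}). Their point-like systems have become a tool for building models of C$^*$-algebras (\cite{ES26,CHS26}). The underlying spaces are inverse limits of contractible spaces. This suffices for cohomological purposes, but such a limit need not even be path-connected.

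In this paper, we show that contractibility is no obstruction to minimality.

\begin{thm}\label{thm:minimal}
There exists an infinite, contractible, compact metric space that admits a minimal, uniquely ergodic homeomorphism.
\end{thm}

Following the strategy of \cite{DPS23}, we then obtain the corresponding statement for general homotopy types.

\begin{thm}\label{thm:types}
Let $W$ be a compact connected ANR, for example a finite connected CW complex. Then $W$ is homotopy equivalent to a compact metric space that admits a minimal homeomorphism.
\end{thm}

Our starting point is an idea of Evington and Sibbel (\cite{ES26}). They build a free dynamical system on a point-like space into a topological graph. The extra coordinate destroys all cycles, and it is invisible to $K$-theory. We use an extra coordinate in the same way, to destroy proper closed invariant sets without changing the homotopy type. For this purpose the auxiliary system need not be minimal, but it must be genuinely contractible, and its contraction must remain equicontinuous under all iterates of the dynamics. Such a system is supplied by the following theorem.

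\begin{thm}\label{thm:profinite}
Let $G$ be a second-countable profinite group of finite cohomological dimension, for example the group $\Z_p$ of $p$-adic integers. Then $G$ acts freely on a contractible compact metric space.
\end{thm}

Theorem~\ref{thm:profinite} answers a second question, namely whether a non-trivial compact group can act freely on a contractible compact Hausdorff space. Baum, D\k{a}browski and Hajac conjectured that a free action of a non-trivial compact group $G$ on a compact space $X$ never admits an equivariant map from the join $X*G$ to $X$ (\cite{BDH15}). This would imply that $X$ is not contractible, and it holds when $G$ has torsion (\cite{Pa15}; see also \cite[Section 2.2]{DHN16}). Chirvasitu and D\k{a}browski recently disproved the conjecture, using null-homotopic equivariant shifts on infinite powers of the $3$-sphere (\cite{CD26}). Those spaces are not contractible. Passing to the inverse limit of the shift gives free actions on point-like spaces; we recall that actions of this kind are also attributed to unpublished work of Bestvina and Edwards.

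We start from a shift of the same type as in \cite{CD26}. The mapping telescope of a null-homotopic equivariant map is contractible, as in the work of Conner and Floyd (\cite{CF59}), but it is not compact. We use the mapping torus instead, which is homotopy equivalent to a circle (cf.\ \cite{Ma65}). We kill this circle by an Eilenberg swindle indexed by a convergent sequence. The swindle was suggested by the spiral in Kinoshita's continuum. Together with \cite{CD26}, our results give the following characterisations.

\begin{thm}\label{thm:free}
\leavevmode
\begin{enumerate}[(i)]
\item A compact abelian group acts freely on a contractible compact Hausdorff space if and only if it is profinite and torsion-free.
\item A countable discrete group acts freely on a contractible compact metric space if and only if it is torsion-free.
\end{enumerate}
\end{thm}

To pass from Theorem~\ref{thm:profinite} to Theorem~\ref{thm:minimal}, we use the auxiliary system as a clock. At times chosen by the clock, every orbit is slowly steered to a prescribed point and back. Steering along Rokhlin towers goes back to Anosov--Katok, Fathi--Herman and Glasner--Weiss (\cite{AK70,FH77,GW79}), who steer by homeomorphisms. Our spaces have too few homeomorphisms for this, so we steer along a contraction. As a contraction is not invertible, we enlarge the space to record the paths travelled. The main point is to do this in such a way that the enlarged space can be shrunk back fibre by fibre, which is what allows contractibility to survive infinitely many steps.

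Unlike the spaces of \cite{DPS18}, the space in Theorem~\ref{thm:minimal} is infinite-dimensional. We do not know whether this can be avoided.

\section{Preliminaries}
\renewcommand{\thethm}{\arabic{thm}}
\numberwithin{thm}{section}

\subsection{Dynamical systems}

By a \emph{compactum} we mean a non-empty, compact, metrisable space. Maps and group actions are continuous. A \emph{system} $(X,T)$ is a compactum $X$ with a homeomorphism $T$. It is \emph{minimal} if every orbit is dense, and \emph{uniquely ergodic} if there is exactly one invariant Borel probability measure. A \emph{contraction} of $X$ is a homotopy $H:X\times[0,1]\to X$ from the identity to a constant map.

The next two results are needed only for Theorem~\ref{thm:types}. We write $Q=[0,1]^\N$ for the Hilbert cube.

\begin{thm}[{\cite[Theorem 1]{GW79}}]\label{thm:GW}
Let $(X,T)$ be a minimal system with $X$ infinite. Let $M$ be a compactum on which some path-connected subgroup of $\mathrm{Homeo}(M)$ acts minimally. Then $X\times M$ admits a minimal homeomorphism.
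\end{thm}

\begin{thm}[{\cite[Theorems 44.1 and 19.4]{Ch76}}]\label{thm:Q}
Let $W$ be a compact connected ANR. Then $W\times Q$ is a Hilbert cube manifold, and the homeomorphisms isotopic to the identity act transitively on it.
\end{thm}

\subsection{Adjunction spaces and families of loops}\label{subsec:loops}

We shall attach compact families of cells, that is, spaces $K\times D^r$ along $K\times S^{r-1}$ with $K$ a compactum. The inclusion $K\times S^{r-1}\subseteq K\times D^r$ is a closed cofibration, and attaching such a family to a compactum produces a compactum. The following facts require no local regularity.

\begin{prop}[{\cite[Section 7.5]{Br06}}]\label{prop:gluing}
Let $A\subseteq B$ be a closed cofibration and let $w:A\to X$ be a map.
\begin{enumerate}[(i)]
\item The homotopy type of $X\cup_w B$ depends only on the homotopy class of $w$.
\item If $c:X\to X'$ is a homotopy equivalence, so is the induced map $X\cup_wB\to X'\cup_{cw}B$.
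\item If $w$ is a homotopy equivalence, so is the canonical map $B\to X\cup_wB$.
\end{enumerate}
\end{prop}

We write $\alpha\cdot\beta$ for the path that traverses $\alpha$ and then $\beta$, and $\alpha^{-1}$ for the reverse of $\alpha$. For a compactum $K$, set
\begin{equation}
\Sigma K_+=(K\times S^1)/(K\times\{1\}).
\end{equation}
A pointed map $\Sigma K_+\to W$ is the same as a continuous family of based loops in $W$ indexed by $K$, and likewise for homotopies. The homotopy classes of such families form a group under concatenation. Pointed maps out of $W$ and reindexing maps into $K$ induce homomorphisms of these groups.

\subsection{Shrinkable maps}

\begin{dfn}[{\cite{Do63}}]
A map $q:X'\to X$ is \emph{shrinkable} if there exist a map $\sigma:X\to X'$ with $q\sigma=\id_X$ and a homotopy $(D_s)_{s\in[0,1]}$ from $\id_{X'}$ to $\sigma q$ with $qD_s=q$ for all $s$.
\end{dfn}

In contrast to general homotopy equivalences, shrinkable maps behave well under inverse limits.

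\begin{lem}\label{lem:limit}
Let $q_k:X_{k+1}\to X_k$, $k\in\N$, be shrinkable maps between compacta. Let $X$ be the inverse limit, with projections $\pi_k:X\to X_k$. Then each $\pi_k$ has a section, and $\pi_1$ is a homotopy equivalence.
\end{lem}
\begin{proof}
Let $\sigma_k$ and $D^k_s$ witness that $q_k$ is shrinkable. The maps $\sigma_k,\sigma_{k+1},\ldots$ define a section $\iota_k:X_k\to X$ of $\pi_k$, and $\iota_{k+1}\sigma_k=\iota_k$. Hence $\iota_{k+1}D^k_s\pi_{k+1}$ is a homotopy from $\iota_{k+1}\pi_{k+1}$ to $\iota_k\pi_k$ that preserves the $k$-th coordinate. Run it during the time interval $[2^{-k},2^{-k+1}]$, and take the identity at time $0$. The $j$-th coordinate is then stationary during $[0,2^{-j+1}]$, so the result is continuous. Thus $\id_X\simeq\iota_1\pi_1$.
\end{proof}

\subsection{Joins and profinite groups}

The join $Y*Y'$ consists of the formal sums $ty+(1-t)y'$ with $t\in[0,1]$, and a group acting on both spaces acts diagonally on it. For a finite group $F$, let $E_nF$ be the join of $n+1$ copies of $F$. This is an $n$-dimensional, $(n-1)$-connected, free $F$-complex, and $E_nF*E_nF=E_{2n+1}F$.

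Let $G$ be a profinite group and $A$ a discrete $G$-module. Then $H^i(G;A)$ is the direct limit, under inflation, of the groups $H^i(G/N;A^N)$ for $N$ open and normal. If $G$ has finite cohomological dimension $\mathrm{cd}(G)$, then $H^i(G;A)=0$ for all $i>\mathrm{cd}(G)+1$. Moreover, $\mathrm{cd}(\Z_p)=1$. See \cite[Chapter I, Sections 2.2 and 3]{Se97}.

\begin{lem}\label{lem:compress}
Let $G$ be a profinite group and let $n\geq\max(2,\mathrm{cd}(G)+1)$ be an integer. Let $N$ be an open normal subgroup and let $m\geq n$. Then, for every sufficiently small open normal subgroup $N'\subseteq N$, there is a $G$-equivariant map $E_m(G/N')\to E_n(G/N)$.
\end{lem}
\begin{proof}
Set $Y=E_n(G/N)$. As $Y$ is simply connected, its homotopy groups are $G/N$-modules. For a finite group $F$, let $\mathcal{E}F$ be the realisation of the simplicial set whose $i$-simplices are the elements of $F^{i+1}$. This is a contractible free $F$-complex that is functorial in $F$. Write $\mathcal{E}F^{(i)}$ for its $i$-skeleton.

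We show by induction on $i\geq n$ that there are an open normal subgroup $N_i\subseteq N$ and an equivariant map $\mathcal{E}(G/N_i)^{(i)}\to Y$. For $i=n$ we can take $N_n=N$, since $Y$ is $(n-1)$-connected.

Given such a map, equivariant obstruction theory (\cite[Section II.3]{tD87}) provides a class in $H^{i+1}(G/N_i;\pi_i(Y))$. It vanishes exactly when the restriction of the map to the $(i-1)$-skeleton extends equivariantly over the $(i+1)$-skeleton. Since $H^{i+1}(G;\pi_i(Y))=0$, the class inflates to zero on $G/N_{i+1}$ for some open normal subgroup $N_{i+1}\subseteq N_i$. By naturality, the inflated class is the obstruction class of the composite
\[
\mathcal{E}(G/N_{i+1})^{(i)}\to\mathcal{E}(G/N_i)^{(i)}\to Y.
\]
This completes the induction.

Finally, $E_m(G/N_m)$ is free and $m$-dimensional, so it maps equivariantly to the $(m-1)$-connected complex $\mathcal{E}(G/N_m)^{(m)}$. Hence any $N'\subseteq N_m$ will do.
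\end{proof}

\section{Main results}

We first prove Theorem~\ref{thm:profinite}, which provides the auxiliary system for Theorem~\ref{thm:minimal}. The following construction turns an equivariant map out of a join into a contractible space.

\begin{prop}\label{prop:swindle}
Let $G$ be a compact group acting on a compactum $Y$. Suppose there is an equivariant map $\mu:Y*Y\to Y$. Then there exist an action of $G$ on a contractible compactum $Z$ and an equivariant map $Z\to Y$.
\end{prop}
\begin{proof}
Let $f,f':Y\to Y$ be the restrictions of $\mu$ to the two ends of the join. For $y,y'\in Y$, the map $\mu$ provides a path from $f(y)$ to $f'(y')$ that depends continuously and equivariantly on $(y,y')$. Fixing $y'$, we see that $f$ is homotopic to a constant map, with value $y_0$ say. Following the path for $(y,y)$ by the reverse of the path for $(f(y),y)$, we obtain a path $k(y)$ in $Y$ from $f(y)$ to $f^2(y)$. It depends continuously and equivariantly on $y$.

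We build $Z$ from $Y$ in three stages. First, let $M$ be the mapping torus of $f$. It is obtained by attaching $Y\times[0,1]$ to $Y$, gluing $(y,0)$ to $y$ and $(y,1)$ to $f(y)$. Let $e(y)$ be the resulting path from $y$ to $f(y)$, and set
\begin{equation}
b(y)=e(y)\cdot k(y)\cdot e(f(y))^{-1},\qquad a_0(y)=e(y)\cdot b(y)^{-1}.
\end{equation}
Then $b(y)$ is a path from $y$ to $f(y)$, and $a_0(y)$ is a loop at $y$.

Second, let $C=\{0,1,2,\ldots\}\cup\{\infty\}$ be a convergent sequence and let $C'=C\setminus\{0\}$. With the convention $\infty+1=\infty$, the map $n\mapsto n+1$ is a homeomorphism $C\to C'$. Form $M'$ by attaching $Y\times C'\times[0,1]$ to $M$, gluing both $(y,n,0)$ and $(y,n,1)$ to $y$. This gives a loop $a_n(y)$ at $y$ for each $n\in C'$. As $0$ is isolated in $C$, the loops $a_n(y)$ depend continuously on $(y,n)\in Y\times C$.

Third, form $Z$ by attaching $Y\times C\times D^2$ to $M'$, gluing the disc with label $(y,n)$ along the loop
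\begin{equation}\label{eqn:word}
w_n(y)=a_{n+1}(y)\cdot b(y)\cdot a_{n+1}(f(y))^{-1}\cdot a_n(f(y))\cdot b(y)^{-1}.
\end{equation}
All three attaching maps are equivariant when $G$ acts on the $Y$-coordinate only. Hence $G$ acts on the compactum $Z$.

We now construct an equivariant map to $Y$, one stage at a time. Suppose $r:Z_0\to Y$ is equivariant and $Z_1=Z_0\cup_w(Y\times K\times D^j)$ with $w$ equivariant. Map $Z_0$ by $r$ to the first end of $Y*Y$. For $t\in[0,1]$ and $v\in S^{j-1}$, send $(y,\kappa,tv)$ to $t\,r(w(y,\kappa,v))+(1-t)y$. This defines an equivariant map $Z_1\to Y*Y$, which we compose with $\mu$. Three applications, starting from $\id_Y$, give an equivariant map $Z\to Y$.

It remains to show that $Z$ is contractible. From here on we ignore the action.

We claim that $M\simeq S^1$. By Proposition~\ref{prop:gluing}(i), we may replace $f$ by the constant map $y_0$. Then collapse each slice $Y\times\{t\}$ with $t\geq\frac12$ to a point. This is a homotopy equivalence, with homotopy inverse induced by $t\mapsto\min(2t,1)$; both homotopies are linear in $t$. The resulting space is the cone on $Y$ with an arc attached at its two ends. By Proposition~\ref{prop:gluing}(ii), it is homotopy equivalent to $S^1$, which proves the claim.

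Let $c:M\to S^1$ be the map that collapses $Y$ to the base point and sends each $e(y)$ to the standard loop $\ell$. The loops $c\circ b(y)$ and $c\circ a_0(y)$ do not depend on $y$. The first is null-homotopic and the second is homotopic to $\ell$. In particular, $c$ is surjective on $\pi_1$, and so it is a homotopy equivalence. By Proposition~\ref{prop:gluing}(ii), it extends to a homotopy equivalence
\begin{equation}
c:M'\to W,\qquad W=S^1\vee\Sigma(Y\times C')_+.
\end{equation}
Write $\bar a_n(y)=c\circ a_n(y)$ for $n\in C'$, and set $\bar a_0(y)=\ell$.

Let $V=\Sigma(Y\times C)_+$, with tautological loops $v_n(y)$. Since $f$ is homotopic to the constant map $y_0$, it follows from \eqref{eqn:word} that the family $c\circ w_n(y)$ is homotopic to the family
\begin{equation}\label{eqn:theta}
\theta\circ v_n(y):=\bar a_{n+1}(y)\cdot\bar a_{n+1}(y_0)^{-1}\cdot\bar a_n(y_0).
\end{equation}
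This formula defines a pointed map $\theta:V\to W$. By Proposition~\ref{prop:gluing}(i) and (ii),
\begin{equation}\label{eqn:cone}
Z\simeq W\cup_\theta\widetilde V,\qquad \widetilde V=(Y\times C\times D^2)/(Y\times C\times\{1\}).
\end{equation}

Define a pointed map $\psi:W\to V$ by $\psi\circ\ell=v_0(y_0)$ and
\begin{equation}
\psi\circ\bar a_{n+1}(y)=v_n(y)\cdot v_n(y_0)^{-1}\cdot v_{n+1}(y_0),\qquad (y,n)\in Y\times C.
\end{equation}
We compute in the groups of Section~\ref{subsec:loops}, so that all homotopies are continuous in $(y,n)$. Putting $y=y_0$ in the definitions gives
\[
\theta\circ v_n(y_0)\simeq\bar a_n(y_0)\quad\text{and}\quad\psi\circ\bar a_n(y_0)\simeq v_n(y_0)
\]
as families indexed by $C$. Hence $\theta\psi\circ\ell\simeq\ell$, and
\begin{align*}
\theta\psi\circ\bar a_{n+1}(y)&\simeq\bar a_{n+1}(y)\cdot\bar a_{n+1}(y_0)^{-1}\cdot\bar a_n(y_0)\cdot\bar a_n(y_0)^{-1}\cdot\bar a_{n+1}(y_0)\simeq\bar a_{n+1}(y),\\
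\psi\theta\circ v_n(y)&\simeq v_n(y)\cdot v_n(y_0)^{-1}\cdot v_{n+1}(y_0)\cdot v_{n+1}(y_0)^{-1}\cdot v_n(y_0)\simeq v_n(y).
\end{align*}
Therefore $\theta$ is a homotopy equivalence.

The inclusion $V\subseteq\widetilde V$ is a closed cofibration, being a pushout of one. Moreover, $\widetilde V$ is contractible because $D^2$ strongly deformation retracts to $1$. By \eqref{eqn:cone} and Proposition~\ref{prop:gluing}(iii), $Z$ is contractible.
\end{proof}

We prove Theorem~\ref{thm:profinite} in a slightly more precise form. The shift on a product in its proof is the device used in \cite{CD26}.

\begin{thm}[Theorem~\ref{thm:profinite}]\label{thm:seed}
Let $G$ be a second-countable profinite group of finite cohomological dimension, and set $n=\max(2,\mathrm{cd}(G)+1)$. Then $G$ acts freely on a contractible compactum $Z$. Moreover, $Z$ admits an equivariant map to $E_n(G/N)$ for every open normal subgroup $N$.
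\end{thm}
\begin{proof}
By Lemma~\ref{lem:compress}, we can choose open normal subgroups $N_1\supseteq N_2\supseteq\cdots$, forming a neighbourhood base at the identity, such that the spaces $Y_j=E_n(G/N_j)$ admit equivariant maps $\mu_j:Y_{j+1}*Y_{j+1}\to Y_j$. The action of $G$ on $Y=\prod_jY_j$ is free. The composites
\[
Y*Y\longrightarrow Y_{j+1}*Y_{j+1}\xrightarrow{\ \mu_j\ }Y_j
\]
are the coordinates of an equivariant map $Y*Y\to Y$.

Proposition~\ref{prop:swindle} now provides a contractible compactum $Z$ with an equivariant map to $Y$. The action on $Z$ is therefore free. Every open normal subgroup $N$ contains some $N_j$, and then $Y_j$ maps equivariantly to $E_n(G/N)$.
\end{proof}

We now turn to Theorem~\ref{thm:minimal}. From here on, $Z$ denotes the space from Theorem~\ref{thm:seed} for the $2$-adic integers, and $S:Z\to Z$ is the action of $1\in\Z_2$. We first show that $(Z,S)$ has Rokhlin towers that cover most of every orbit.

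\begin{lem}\label{lem:tower}
Let $B$ be a power of $2$ and let $\eta>0$. There exist $K\in\N$ and a map $\varphi:Z\to[0,1]$ such that, for every $z\in Z$,
\begin{enumerate}[(i)]
\item $\varphi(z)\varphi(S^mz)=0$ whenever $0<m<B$;
\item $\varphi(S^mz)=1$ for at least $(1-\eta)K/B$ of the integers $0\leq m<K$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $\Delta=6B$. Let $K\geq 2B$ be a power of $2$ with $12(4\Delta+2)\leq\eta K$. By Theorem~\ref{thm:seed}, it suffices to construct $\varphi$ on $E_2(\Z/K)$.

A point of this space has the form $y=t_1g_1+t_2g_2+t_3g_3$ with $g_i\in\Z/K$, and $S$ adds $1$ to each $g_i$. Write $|g|$ for the distance from $g$ to $0$ in $\Z/K$. The weights
\begin{equation}
w_i(y)=t_i\,2^{-i|g_i|},\qquad i=1,2,3,
\end{equation}
are continuous and do not vanish simultaneously. Say that $i$ \emph{leads by $r$} at $y$ if $w_i(y)\geq2^rw_j(y)$ for both $j\neq i$. This forces $t_i>0$. Applying $S^{\pm1}$ changes each weight by a factor of at most $2^3$, so it reduces a lead by at most $6$.

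Let $F$ be the set of $y$ at which some $i$ with $B\mid g_i$ leads by $\Delta+1$. Let $O$ be the set of $y$ at which some $i$ with $B\mid g_i$ satisfies $w_i(y)>2^\Delta w_j(y)$ for both $j\neq i$. Then $F$ is closed, $O$ is open and $F\subseteq O$. Choose $\varphi$ equal to $1$ on $F$ and to $0$ outside $O$.

Suppose $i$ witnesses that $y\in O$, and let $0<m<B$. Then $w_i$ is still strictly the largest weight at $S^my$, but $B\nmid g_i+m$. Hence $S^my\notin O$, which proves (i).

For (ii), fix $y$ and consider $i\neq j$ with $t_i,t_j>0$. We can cut $\Z/K$ into at most four arcs on each of which
\[
m\mapsto\log_2\frac{w_i(S^my)}{w_j(S^my)}
\]
is an arithmetic progression with difference $\pm i\pm j\neq0$. So this function has absolute value less than $2\Delta+1$ for at most $4(4\Delta+2)$ values of $m$. There are at most three such pairs $\{i,j\}$. Hence, for at least $(1-\eta)K$ values of $m\in\Z/K$, some $i$ leads by $2\Delta+1$ at $S^my$.

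For such $m$ and $i$, choose $m'\in\{m-B+1,\ldots,m\}$ with $B\mid g_i+m'$. Then $S^{m'}y\in F$. Each $m'$ arises from at most $B$ values of $m$, so (ii) follows.
\end{proof}

Our induction takes place within the following class of systems.

\begin{dfn}
A system $(X,T)$ is \emph{equicontractible} if $X$ has a contraction $H$ such that the paths $t\mapsto T^mH(x,t)$, for $x\in X$ and $m\in\Z$, form an equicontinuous family.
\end{dfn}

The system $(Z,S)$ is equicontractible because $S$ belongs to a compact group acting on $Z$. A product of two equicontractible systems is clearly equicontractible.

\begin{lem}\label{lem:dominate}
Let $(E,T_E)$ and $(X',T')$ be systems, with the first equicontractible. Let $j:E\to X'$ and $r:X'\to E$ be maps, with $j$ equivariant. If $\id_{X'}$ is homotopic to $jr$ through equivariant maps, then $(X',T')$ is equicontractible.
\end{lem}
\begin{proof}
Let $(D_s)$ be the homotopy and let $H$ witness that $E$ is equicontractible. Contract $X'$ by following $D_s(\xi)$ with $jH(r(\xi),t)$. We have
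\[
T'^mD_s(\xi)=D_s(T'^m\xi)\quad\text{and}\quad T'^mjH(r(\xi),t)=jT_E^mH(r(\xi),t).
\]
Equicontinuity therefore follows from the uniform continuity of $D$ and $j$.
\end{proof}

The next proposition is the inductive step.

\begin{prop}\label{prop:step}
Let $(X,T)$ be an equicontractible system and let $d$ be a compatible metric on $X$. Let $y\in X$, $g\in C(X,\R)$ and $\varepsilon>0$. Then there exist an equicontractible system $(X',T')$, a shrinkable map $q:X'\to X$, and numbers $L\in\N$ and $c\in\R$ with the following property. For every $\xi\in X'$, the points $x_m=q(T'^m\xi)$ satisfy
\begin{enumerate}[(i)]
\item $d(x_{m+1},Tx_m)\leq\varepsilon$ for all $m\in\Z$;
\item $x_m=y$ for some $0\leq m<L$;
\item $\big|\frac1L\sum_{m=0}^{L-1}g(x_m)-c\big|\leq\varepsilon$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: Paths.} Let $H$ witness equicontractibility. Define $\kappa(x,\cdot)=H(x,\cdot)\cdot H(y,\cdot)^{-1}$, a path from $x$ to $y$ parameterised by $[0,1]$. Set
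\begin{equation}
\omega(r)=\sup\{d(T^m\kappa(x,s),T^m\kappa(x,t)):x\in X,\ m\in\Z,\ |s-t|\leq r\}.
\end{equation}
Then $\omega$ is non-decreasing and $\omega(r)\to0$ as $r\to0$. Let $\A$ be the set of paths $\alpha:[0,1]\to X$ such that
\begin{equation}
d(T^m\alpha(s),T^m\alpha(t))\leq\omega(|s-t|)\qquad\text{for all }m\in\Z\text{ and }s,t\in[0,1].
\end{equation}
By the Arzel\`a--Ascoli theorem, $\A$ is a compactum in the uniform topology. It is closed under composition with $T^{\pm1}$ and under precomposition with $1$-Lipschitz maps $[0,1]\to[0,1]$.

For $\lambda\in[0,1]$, we write $\alpha^\lambda(t)=\alpha(\min(t,\lambda))$ for the path \emph{stopped at $\lambda$}. Choose $R\in\N$ with $\omega(1/R)\leq\varepsilon$. Call a sequence $(\lambda_m)_{m\in\Z}$ in $[0,1]$ \emph{slow} if $|\lambda_{m+1}-\lambda_m|\leq1/R$ for all $m$. Maxima, minima and convex combinations of slow sequences are slow.

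\emph{Step 2: The schedule.} Choose $0<\eta<\frac12$ with $6\eta\|g\|\leq\varepsilon$. Choose a power of two $B\geq2R/\eta$ and set $P=B-2R$. Let $K$ and $\varphi$ be given by Lemma~\ref{lem:tower} for $B$ and $\eta/2$. Let $L\geq4B/\eta$ be a multiple of $K$.

Given $z\in Z$, call $n\in\Z$ a \emph{marker} if $\varphi(S^nz)>0$ and a \emph{full marker} if $\varphi(S^nz)=1$. Distinct markers differ by at least $B$. Every interval of $L$ consecutive integers contains at least
\begin{equation}\label{eqn:full}
(1-\eta/2)L/B\geq(1-\eta)L/B+2
\end{equation}
full markers.

Define
\begin{equation}
\beta(i)=\max\Big(0,\,1-\frac{\operatorname{dist}(i,[0,P-1])}{R}\Big),\qquad h_m(z)=\sum_{n\in\Z}\varphi(S^nz)\beta(m-n).
\end{equation}
The term belonging to a marker $n$ is supported in the block $[n-R,n+P+R-1]$ and vanishes at both ends of it. These blocks have $B$ elements, so they are disjoint. Hence $h(z)=(h_m(z))_m$ is slow. Moreover, $h_m(z)=1$ exactly when $n\leq m<n+P$ for some full marker $n$.

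For $x\in X$, define $A_m(x,z)\in\A$ as follows. If $h_m(z)=0$, it is the constant path at $x$. Otherwise, let $n$ be the marker whose block contains $m$, and set
\begin{equation}\label{eqn:A}
A_m(x,z)(t)=T^{-n}\kappa\big(T^nx,\min(t,h_m(z))\big).
\end{equation}
The map $A_m$ is continuous, since $n$ is locally constant where $h_m>0$ and $A_m(x,z)$ stays within $\omega(h_m(z))$ of $x$. If $h_m(z)$ and $h_{m+1}(z)$ are both positive, then $m$ and $m+1$ lie in the same block. So in all cases
\begin{equation}\label{eqn:agree}
A_m(x,z)\text{ and }A_{m+1}(x,z)\text{ agree on }[0,\min(h_m(z),h_{m+1}(z))].
\end{equation}
We also have
\begin{equation}\label{eqn:equiv}
h_m(Sz)=h_{m+1}(z),\qquad A_m(Tx,Sz)=T\circ A_{m+1}(x,z).
\end{equation}

For a sequence $u=(u_m)$ in $[0,1]$, call $n$ a \emph{good time} if $u_m=1$ for all $n\leq m<n+P$. Call $u$ \emph{rich} if every interval of $L$ consecutive integers contains at least $(1-\eta)L/B$ good times. Richness is a closed, shift-invariant condition, and it is preserved when $u$ is increased.

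We shall also need the schedule with a gap around time $0$, given by
\begin{equation}
h^\flat_m(z)=\min\big(h_m(z),\max(0,|m|/R-2)\big).
\end{equation}
This sequence is slow. It vanishes for $|m|\leq2R$ and equals $h_m(z)$ for $|m|\geq3R$. A full marker $n$ is a good time for $h^\flat(z)$ unless $[n,n+P-1]$ meets $(-3R,3R)$. The exceptional $n$ lie in an interval of fewer than $P+6R\leq2B$ integers, so there are at most two of them. By \eqref{eqn:full}, $h^\flat(z)$ is rich, and hence so is $h(z)$.

\emph{Step 3: The system $(X',T')$.} Let $X'$ be the set of all
\[
\xi=\big(x,z,(u_m,\lambda_m,\alpha_m)_{m\in\Z}\big)\in X\times Z\times\big([0,1]\times[0,1]\times\A\big)^\Z
\]
such that, for all $m\in\Z$,
\begin{enumerate}[(a)]
\item $u$ and $\lambda$ are slow, and $u_m\leq\min(\lambda_m,h_m(z))$;
\item $\alpha_m(0)=x$ and $\alpha_m=\alpha_m^{\lambda_m}$;
\item $\alpha_m$ and $\alpha_{m+1}$ agree on $[0,\min(\lambda_m,\lambda_{m+1})]$;
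\item $\alpha_m$ and $A_m(x,z)$ agree on $[0,u_m]$;
\item $u$ is rich.
\end{enumerate}
Informally, $\alpha_m$ is an excursion from $x$ of duration $\lambda_m$ that changes slowly with $m$. The number $u_m$ certifies that an initial part of it follows the schedule.

All five conditions are closed. By \eqref{eqn:agree}, the point
\begin{equation}
j(x,z)=\big(x,z,(h_m(z),h_m(z),A_m(x,z))_m\big)
\end{equation}
belongs to $X'$. So $X'$ is a compactum. Define
\begin{equation}
T'\xi=\big(Tx,Sz,(u_{m+1},\lambda_{m+1},T\circ\alpha_{m+1})_m\big),\qquad q(\xi)=\alpha_0(1).
\end{equation}
By \eqref{eqn:equiv}, $T'$ is a homeomorphism of $X'$ and $j:X\times Z\to X'$ is equivariant. Note that
\begin{equation}\label{eqn:visible}
x_m=q(T'^m\xi)=T^m\alpha_m(1)=T^m\alpha_m(\lambda_m).
\end{equation}

\emph{Step 4: Properties (i)--(iii).} By (b) and (c), both $\alpha_m(\lambda_m)$ and $\alpha_{m+1}(\lambda_{m+1})$ lie on the longer of the two paths $\alpha_m,\alpha_{m+1}$, at parameters at most $1/R$ apart. Hence \eqref{eqn:visible} and the definition of $\A$ give $d(x_{m+1},Tx_m)\leq\omega(1/R)\leq\varepsilon$. This is (i).

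Let $n$ be a good time for $u$. Since $u\leq h(z)$, it is a full marker. By (d) and \eqref{eqn:A}, we have $\alpha_m(1)=T^{-n}y$ for $n\leq m<n+P$. Therefore
\begin{equation}\label{eqn:block}
(x_n,x_{n+1},\ldots,x_{n+P-1})=(y,Ty,\ldots,T^{P-1}y).
\end{equation}
By (e), there is a good time in $[0,L)$, which proves (ii).

Set $c=\frac1P\sum_{i=0}^{P-1}g(T^iy)$. The intervals $[n,n+P)$ for good times $n\in[0,L)$ are disjoint, and all but at most one of them lie in $[0,L)$. The number of integers in $[0,L)$ that are not covered by those lying in $[0,L)$ is at most
\[
L-(1-\eta)\frac{LP}{B}+P\leq\Big(\eta+\frac{2R}{B}\Big)L+B\leq3\eta L.
\]
By \eqref{eqn:block}, the average in (iii) differs from $c$ by at most $6\eta\|g\|\leq\varepsilon$.

\emph{Step 5: Equicontractibility.} We shall use the following operation, which we call \emph{lowering}. Let $\xi\in X'$, and let $u'\leq u$ and $\lambda'\leq\lambda$ be slow sequences with $u'\leq\lambda'$ and $u'$ rich. Replacing $(u_m,\lambda_m,\alpha_m)$ by $(u'_m,\lambda'_m,\alpha_m^{\lambda'_m})$ preserves (a)--(e), and the result depends continuously on the data.

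First keep $u$ fixed and lower $\lambda$ linearly to $u$. By (d), the coordinates then take the form $(u_m,u_m,A_m(x,z)^{u_m})$. Next, keep this form and increase $u$ linearly to $h(z)$. Condition (c) holds throughout by \eqref{eqn:agree}, and $u$ remains rich.

Both deformations commute with $T'$, and together they move $\xi$ to $j(x,z)$. As $X\times Z$ is equicontractible, Lemma~\ref{lem:dominate} shows that $(X',T')$ is equicontractible.

\emph{Step 6: Shrinkability.} For $\nu\in[0,1]$, set $\tau_m(\nu)=\max(0,\nu-|m|/R)$. This is a slow sequence that vanishes for $|m|\geq R$. Given $z\in Z$, $\nu\in[0,1]$ and $\alpha\in\A$, define a point $\Xi(z,\nu,\alpha)$ with first two coordinates $x=\alpha(0)$ and $z$, and with
\begin{equation}
(u_m,\lambda_m,\alpha_m)=
\begin{cases}
\big(0,\tau_m(\nu),\alpha^{\tau_m(\nu)}\big),&|m|\leq R,\\[2pt]
\big(h^\flat_m(z),h^\flat_m(z),A_m(x,z)^{h^\flat_m(z)}\big),&|m|\geq R.
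\end{cases}
\end{equation}
The two formulae agree when $|m|=R$. Since $h^\flat(z)$ is slow and rich, $\Xi$ is a continuous map into $X'$. It satisfies $q(\Xi(z,\nu,\alpha))=\alpha(\nu)$.

Let $(z,s)\mapsto z_s$ be a contraction of $Z$ to a point $z_*$. Write $\bar x$ for the constant path at $x$, and set $\sigma(x)=\Xi(z_*,0,\bar x)$. Then $q\sigma=\id_X$. We deform $\xi\in X'$ to $\sigma q(\xi)$ in four moves.

Write $\tau_m=\tau_m(\lambda_0)$. Since $\lambda$ is slow, we have $\lambda_k\geq\tau_m$ for all $k$ between $0$ and $m$. By (c), it follows that
\begin{equation}\label{eqn:tent}
\alpha_m^{\tau_m}=\alpha_0^{\tau_m}\qquad\text{for all }m\in\Z.
\end{equation}
In each move, $u$, $\lambda$ and $\alpha$ denote the coordinates at the start of that move.
\begin{enumerate}[(1)]
\item Keep $u$ fixed and lower $\lambda$ linearly to $\max(u,\tau)$. Afterwards, the coordinates with $|m|\geq R$ have the form $(u_m,u_m,A_m(x,z)^{u_m})$.
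\item Increase $u$ linearly to $\max(u,h^\flat(z))$, keeping the form just described for $|m|\geq R$. The coordinates with $|m|\leq2R$ do not change. Condition (c) holds for pairs of consecutive indices with absolute values at least $R$ by \eqref{eqn:agree}, and all other pairs are unchanged. Throughout, $u$ is slow and rich and $\lambda=\max(u,\tau)$. So we remain in $X'$.
\item Lower $u$ linearly to $h^\flat(z)$, and lower $\lambda$ with it so that $\lambda=\max(u,\tau)$ throughout. This is allowed because $h^\flat(z)$ is rich. By (d) and \eqref{eqn:tent}, we arrive at $\Xi(z,\lambda_0,\alpha_0)$.
\item Follow the path
\[
s\mapsto\Xi\big(z_s,\ (1-s)\lambda_0,\ t\mapsto\alpha_0(\min(t+s\lambda_0,\lambda_0))\big),\qquad s\in[0,1].
\]
It starts at $\Xi(z,\lambda_0,\alpha_0)$ and ends at $\sigma(\alpha_0(\lambda_0))$.
\end{enumerate}
The first three moves leave $\lambda_0$ and $\alpha_0$ unchanged, since $u_0\leq\lambda_0=\tau_0$ throughout. During the fourth, $q$ has the constant value $\alpha_0(\lambda_0)=q(\xi)$. All four moves depend continuously on $\xi$. Hence $q$ is shrinkable.
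\end{proof}

We now iterate Proposition~\ref{prop:step}. The bonding maps are only approximately equivariant, so the homeomorphism is obtained as a limit.

\begin{thm}[Theorem~\ref{thm:minimal}]
There exists an infinite, contractible, compact metric space that admits a minimal, uniquely ergodic homeomorphism.
\end{thm}
\begin{proof}
We construct equicontractible systems $(X_k,T_k)$ with metrics $d_k$, and shrinkable $1$-Lipschitz maps $q_k:X_{k+1}\to X_k$. For $j\leq k$, we write $q_{j,k}:X_k\to X_j$ for the composite of the bonding maps. Start with $X_1=[0,1]$ and $T_1=\id$.

Fix a sequence $(j(k),i(k))_{k\in\N}$ with $j(k)\leq k$ that takes every value in $\N\times\N$ infinitely often. As soon as $X_j$ has been constructed, fix a dense sequence $(y_{j,i},g_{j,i})_{i\in\N}$ in $X_j\times C(X_j,\R)$.

Suppose $(X_k,T_k,d_k)$ has been constructed, and let $(j,i)=(j(k),i(k))$. Choose $y_k\in X_k$ with $q_{j,k}(y_k)=y_{j,i}$, and set $g_k=g_{j,i}\circ q_{j,k}$. In the following choices, terms with index $k-1$ are omitted when $k=1$. Set $M_k=\max(k,M_{k-1},L_{k-1})$. Choose $0<\delta_k\leq\min(2^{-k},\delta_{k-1}/2)$ such that, whenever $d_k(a,b)\leq2\delta_k$,
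\begin{equation}\label{eqn:modulus}
d_k(T_k^{\pm1}a,T_k^{\pm1}b)\leq2^{-k}\quad\text{and}\quad|g_{k-1}(q_{k-1}a)-g_{k-1}(q_{k-1}b)|\leq2^{-k}.
\end{equation}

By the uniform continuity of $T_k^{\pm1}$, there is $0<\varepsilon_k\leq2^{-k}$ with the following property: every sequence $(x_m)_{m\in\Z}$ in $X_k$ with $d_k(x_{m+1},T_kx_m)\leq\varepsilon_k$ for all $m$ satisfies $d_k(x_m,T_k^mx_0)\leq\delta_k$ for $|m|\leq M_k$. Apply Proposition~\ref{prop:step} to $y_k$, $g_k$ and $\varepsilon_k$ to obtain $(X_{k+1},T_{k+1})$, $q_k$, $L_k$ and $c_k$. Then
\begin{equation}\label{eqn:close}
d_k(q_kT_{k+1}^m\xi,T_k^mq_k\xi)\leq\delta_k\qquad\text{for }\xi\in X_{k+1},\ |m|\leq M_k.
\end{equation}
Let $d_{k+1}$ be the sum of any compatible metric on $X_{k+1}$ and the pull-back of $d_k$. This completes the recursion.

Let $X$ be the inverse limit, with projections $\pi_k$. By Lemma~\ref{lem:limit}, $X$ is a contractible compactum that maps onto $[0,1]$. In particular, it is infinite.

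Fix $m\in\Z$. By \eqref{eqn:close}, for each $j$ the maps $q_{j,k}T_k^m\pi_k:X\to X_j$ converge uniformly as $k\to\infty$. The limits are compatible with the bonding maps, so they define a map $T^{(m)}:X\to X$. Summing \eqref{eqn:close} gives
\begin{equation}\label{eqn:limit}
d_k(\pi_kT^{(m)}\xi,T_k^m\pi_k\xi)\leq2\delta_k\qquad\text{for }\xi\in X,\ |m|\leq M_k.
\end{equation}
For $e=\pm1$ and $k>|m|$, it follows from \eqref{eqn:limit} and \eqref{eqn:modulus} that
\[
d_k(\pi_kT^{(e)}T^{(m)}\xi,\pi_kT^{(m+e)}\xi)\leq2\delta_k+2^{-k}+2\delta_k.
\]
The bonding maps are $1$-Lipschitz, so letting $k\to\infty$ gives $T^{(e)}T^{(m)}=T^{(m+e)}$. Since $T^{(0)}=\id$, the map $T=T^{(1)}$ is a homeomorphism and $T^m=T^{(m)}$ for all $m$.

Fix $(j,i)$, and let $k$ be one of the infinitely many indices with $(j(k),i(k))=(j,i)$. Let $\xi\in X$. As $L_k\leq M_{k+1}$, we may apply \eqref{eqn:limit} at level $k+1$ for all $0\leq m<L_k$. By Proposition~\ref{prop:step}(ii), one such $m$ satisfies
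\[
d_j(\pi_jT^m\xi,y_{j,i})\leq2\delta_{k+1}.
\]
Letting $k\to\infty$ and varying $i$, we see that the orbit of $\xi$ has dense image in $X_j$. This holds for every $j$, so the orbit is dense in $X$. Hence $T$ is minimal.

Similarly, Proposition~\ref{prop:step}(iii), together with \eqref{eqn:limit} and \eqref{eqn:modulus} at level $k+1$, gives
\[
\Big|\frac1{L_k}\sum_{m=0}^{L_k-1}g_{j,i}(\pi_jT^m\xi)-c_k\Big|\leq2^{-k}+2^{-k-1}\qquad\text{for all }\xi\in X.
\]
The integral of $g_{j,i}\circ\pi_j$ against any invariant probability measure is therefore within $2^{-k+1}$ of $c_k$. Letting $k\to\infty$, all such measures agree on $g_{j,i}\circ\pi_j$. These functions are dense in $C(X,\R)$, so $T$ is uniquely ergodic.
\end{proof}

The passage to other homotopy types uses skew products, as in \cite{DPS23}.

\begin{thm}[Theorem~\ref{thm:types}]
Let $W$ be a compact connected ANR. Then $W$ is homotopy equivalent to a compact metric space that admits a minimal homeomorphism.
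\end{thm}
\begin{proof}
Let $(X,T)$ be the system from Theorem~\ref{thm:minimal}. By Theorem~\ref{thm:Q}, the path component of the identity in $\mathrm{Homeo}(W\times Q)$ acts transitively on $W\times Q$. By Theorem~\ref{thm:GW}, the space $X\times W\times Q$ admits a minimal homeomorphism. It is homotopy equivalent to $W$ because $X$ and $Q$ are contractible.
\end{proof}

It remains to prove the two characterisations of groups that act freely on contractible spaces.

\begin{thm}[Theorem~\ref{thm:free}]
\leavevmode
\begin{enumerate}[(i)]
\item A compact abelian group acts freely on a contractible compact Hausdorff space if and only if it is profinite and torsion-free.
\item A countable discrete group acts freely on a contractible compact metric space if and only if it is torsion-free.
\end{enumerate}
\end{thm}
\begin{proof}
(i) Suppose that a non-trivial compact abelian group $G$ acts freely on a compact Hausdorff space $X$ with a contraction $H$. Then
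\[
(1-t)x+tg\mapsto gH(g^{-1}x,t)
\]
is an equivariant map $X*G\to X$. By the main theorem of \cite{CD26}, a non-trivial compact abelian group admits a free action with such a map only if it is profinite and torsion-free.

Conversely, a torsion-free profinite abelian group is a product of groups of the form $\Z_p$ (\cite[Section 4.3]{RZ10}). It acts freely on the product of the corresponding spaces from Theorem~\ref{thm:profinite}, and this product is contractible.

(ii) Necessity follows by applying (i) to finite cyclic subgroups. For sufficiency, let $\Gamma$ be torsion-free and let $(X,T)$ be the system from Theorem~\ref{thm:minimal}. For $\gamma\in\Gamma\setminus\{1\}$, set
\[
X_\gamma=\{\xi\in X^\Gamma:\xi(\gamma h)=T\xi(h)\text{ for all }h\in\Gamma\}.
\]
Since $\gamma$ has infinite order, $X_\gamma$ is homeomorphic to a countable power of $X$. The group $\Gamma$ acts on it by right translation. If $\gamma$ fixed some $\xi\in X_\gamma$, then $\xi(1)=\xi(\gamma)=T\xi(1)$, which is impossible. Hence $\Gamma$ acts freely on the contractible compactum $\prod_{\gamma\neq1}X_\gamma$.
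\end{proof}

We close with two remarks on the spaces that we have constructed.

\begin{rmk}
The convergent sequence in Proposition~\ref{prop:swindle} cannot be replaced by a finite set, because the proof uses a homeomorphism from $C$ onto $C\setminus\{0\}$. Some failure of local regularity is unavoidable: by the Lefschetz fixed point theorem, neither the space in Theorem~\ref{thm:minimal} nor, for non-trivial $G$, the space in Theorem~\ref{thm:profinite} can be an ANR.
\end{rmk}

\begin{rmk}
The space $Z$ contains the infinite product $\prod_jY_j$, and the space $X$ of Theorem~\ref{thm:minimal} contains a copy of $X_2$ and hence of $Z$. Both are therefore infinite-dimensional. Our methods leave open whether an infinite, finite-dimensional, contractible compactum can admit a minimal homeomorphism.
\end{rmk}

\end{document}
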